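# Finite-time blow-up in fully parabolic chemotaxis systems with logistic damping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that logistic damping need not prevent blow-up in the fully parabolic Keller–Segel system. In every dimension $n\ge3$, and for every ratio of the diffusion coefficients, there are smooth nonnegative solutions that blow up in finite time despite a source $\lambda u-\mu u^a$. This holds for all $\mu>0$ if $1<a<2$, and for all small $\mu>0$ if $a=2$. More generally, for sensitivities growing like $u^b$ with $\frac4{n+2}<b<2$, the critical damping exponent is exactly $a=b+1$. The result covers the multiple sclerosis model of Desvillettes, Giunta, Morgan and Tang. The proof constructs backward self-similar solutions of the fully parabolic system.

## 1. Introduction and results

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain. We impose homogeneous Neumann conditions on $u$ and $v$ throughout. The Keller–Segel system with logistic source is

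$$
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+\lambda u-\mu u^a,\qquad \tau v_t=\Delta v-v+u, \tag{1}
$$

where $\chi,\mu,\tau>0$, $\lambda\in\mathbb R$ and $a>1$. It is a special case of

$$
\begin{aligned}
u_t&=\Delta u-\chi\nabla\cdot(f(u)\nabla v)+\lambda u-\mu u^a,\\
\tau v_t&=\Delta v-\sigma v+u+\delta z,\qquad z_t=g(u)(1-z).
\end{aligned}\tag{2}
$$

Here $\sigma,\delta\ge0$ and $0\le g\in C^1([0,\infty))$. We assume $f\in C^2([0,\infty))$, $f(0)=0$, and
$$f(s)=s^b+O(s^{b'})\quad\text{as }s\to\infty,\qquad 0\le b'<b.$$

After rescaling $v$, the case $\lambda=\mu=1$, $\sigma=\tau$ is the multiple sclerosis model of Desvillettes, Giunta, Morgan and Tang [1]. They prove global boundedness when $\max\{b-1,b/2\}<a/(n+2)$. Behind this and many similar results is the question of how much damping is actually necessary.

### Previous results

For (1) with $a=2$, solutions are global and bounded if $n=2$ [2]. In convex domains the same holds for every $n$ if $\mu>n\chi/4$, by Winkler [3] for $\tau=1$ and Jiang [4] for all $\tau$. Global weak solutions exist for all $\mu>0$ (Lankeit [5]).

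Without the source, finite-time blow-up for $n\ge3$ is due to Winkler [6]; see [7] for nonlinear sensitivities. These proofs use an energy structure that the source destroys. With the source, Winkler [8] showed that arbitrarily large densities can emerge.

Blow-up despite logistic damping is known for parabolic–elliptic simplifications ($\tau=0$), by Winkler [9], Fuest [10], and Liu, Wang and Zhou [11]. The last paper reaches the sharp range $\mu<\chi/3$ for $n=3$, $a=2$.

For the fully parabolic system (1), I know of no blow-up result for any $a>1$. The case $a=2$, $n\ge3$, $\mu$ small is a long-standing problem, still recorded as open in [12].

### New results

**Theorem 1.** *Let $n\ge3$ and $\tau>0$. Let $\Omega$ be any smooth bounded domain if $n\le9$, and a ball if $n\ge10$. There is $\mu_0=\mu_0(n,\tau)>0$ with the following property. Suppose that*
$$1<a<2,\qquad\text{or}\qquad a=2\ \text{ and }\ \mu\le\mu_0\chi .$$
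*Then there are nonnegative $u_0,v_0\in C_c^\infty(\Omega)$, with $\int u_0$ arbitrarily small, for which the classical solution of (1) blows up at a finite time $T$. Moreover, $(T-t)\|u(t)\|_\infty$ has a finite positive limit as $t\uparrow T$.*

For the general statement, call $(N,b)$ **admissible** if $N\ge2$ is an integer and
$$\frac4{N+2}<b<2,\qquad \Big(N+2-\frac4b\Big)^2<8\Big(N-\frac2b\Big).$$
In particular, $(N,1)$ is admissible exactly for $3\le N\le9$. Put $\alpha=2/b$. Radial self-similar profiles on $\mathbb R^N$ solve, for some constant $\kappa$,

$$
\begin{aligned}
\Delta U-\nabla\cdot(U^b\nabla V)-\nu U^{b+1}&=\tfrac12(\alpha U+rU'),\\
\Delta V+U&=\tfrac\tau2\big(\kappa+(\alpha-2)V+rV'\big).
\end{aligned}\tag{3}
$$

**Theorem 2.** *Let $(N,b)$ be admissible and $\tau>0$. There is $\nu_0=\nu_0(N,b,\tau)>0$ such that, for each $\nu\in[0,\nu_0]$, system (3) has a smooth radial solution with $V'<0$ for $r>0$ and*

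$$
C^{-1}\le(1+r)^{\alpha}U\le C,\qquad |V'|\le C(1+r)^{1-\alpha},\qquad|\Delta V|\le C(1+r)^{-\alpha}. \tag{4}
$$

*For $\nu=0$ there are infinitely many such profiles $U$.*

To my knowledge this is new even for $b=\tau=1$, $\nu=0$. We place these profiles in $\Omega$ in one of two ways.

- **(A)** $N=n$. The domain $\Omega$ and the point $x_0\in\Omega$ are arbitrary, and $\xi(x)=x-x_0$.
- **(B)** $N<n$, and $\Omega$ is a ball centred at $0$. Write $x=(x',x'')\in\mathbb R^{N-1}\times\mathbb R^{n-N+1}$. Fix $x_0\in\Omega$ with $x_0''\neq0$ and put $\xi(x)=(x'-x_0',\,|x''|-|x_0''|)$.

The set $\Gamma=\{\xi=0\}$ is a point in case (A) and a sphere in case (B).

**Theorem 3.** *Let $(N,b)$ be admissible and assume (A) or (B). Suppose that either $a<b+1$, in which case put $\nu=0$, or $a=b+1$ and $\nu:=\mu/\chi\le\nu_0$. Let $U$ be a corresponding profile from Theorem 2.*

*Let $u_*,v_*,z_0\in C^\infty(\overline\Omega)$ be nonnegative, and radial in case (B). Assume that $z_0\le1$ and that $u_*,v_*$ satisfy the Neumann condition. Then there are nonnegative $\hat u,\hat v\in C_c^\infty(\Omega)$ and $T>0$ such that the classical solution of (2) with data $(u_*+\hat u,v_*+\hat v,z_0)$ exists on $[0,T)$ and satisfies*

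$$
\lim_{t\uparrow T}\ \sup_{x\in\Omega}\Big|(T-t)^{1/b}u(x,t)-\chi^{-1/b}\,U\Big(\frac{\xi(x)}{\sqrt{T-t}}\Big)\Big|=0. \tag{5}
$$

*The blow-up set of $u$ is exactly $\Gamma$. Both $T$ and $\int\hat u$ can be made arbitrarily small, with $\hat u,\hat v$ supported arbitrarily close to $\Gamma$.*

Theorem 1 follows by taking $f(s)=s$, $\sigma=1$, $\delta=0$ and $u_*=v_*=0$, with $N=n$ if $n\le9$ and $N=3$ otherwise.

**Corollary 4.** *Let $n\ge2$ and $\frac4{n+2}<b<2$. Let $\Omega$ be a ball, or any smooth bounded domain if $n\le6$. Consider nonnegative classical solutions of (2).*

1. *If $a<b+1$, finite-time blow-up occurs for all $\chi,\mu>0$.*
2. *If $a=b+1$, finite-time blow-up occurs when $\mu/\chi$ is small, and all solutions are global when $\mu/\chi$ is large.*
3. *If $a>b+1$, all solutions are global.*

The blow-up assertions are new; the global existence assertions follow from a known argument [13]. For the model of [1] with $a=2$ and $n=2,3$, the critical growth of the sensitivity is therefore linear. When $n=3$, linear sensitivity already produces blow-up for large $\chi$.

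The constant $\mu_0$ is not explicit, and we do not claim that the blow-up is stable.

### Method

We match a concentrated steady state to a perturbation of the singular steady state. This strategy is known for the semilinear heat equation [14] and for the parabolic–elliptic Keller–Segel system [15, 16]. There the profile equation is scalar and its linearization is Kummer's equation.

Here the profile equation is a four-dimensional system, and matching requires a transversality property. Lemma 6, the main new step, proves it for every $\tau>0$ by analytic continuation in $r^2$ and a moment argument.

To pass to bounded domains, we use that the linearized flow has only finitely many unstable modes, as in [14, 17], together with an inner–outer decomposition in the spirit of [18].

## 2. Self-similar profiles

### 2.1. A first-order system

Set
$$d=N-\alpha,\qquad\theta=\tfrac{N+2}2-\alpha,\qquad\omega=\sqrt{2d-\theta^2}.$$
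Admissibility says that $\alpha>1$, $\theta>0$ and $2d>\theta^2$. Note that

$$
d-\theta=\theta+\alpha-2=\tfrac{N-2}2\ge0. \tag{6}
$$

For solutions regular at the origin, the first equation of (3) integrates to
$$U'=U^bV'+\frac r2U-\frac d2r^{1-N}M,\qquad M=\int_0^r\Big(U-\frac{2\nu}dU^{b+1}\Big)s^{N-1}ds.$$
Define $Y=(m,p,w,k)$ by
$$m=r^{-d}M,\quad p=r^\alpha U,\quad w=-r^{\alpha-1}V',\quad k=r^{\alpha-2}\big(\kappa+(\alpha-2)V\big).$$
With $\rho=r^2/2$ and $D=r\partial_r=2\rho\partial_\rho$, system (3) becomes

$$
\begin{aligned}
Dm&=p-dm-\tfrac{\nu}{d\rho}p^{b+1},&\qquad Dp&=\alpha p-p^bw+\rho(p-dm),\\
Dw&=p-dw+\tau\rho(w-k),& Dk&=(2-\alpha)(w-k).
\end{aligned}\tag{7}
$$

Conversely, suppose a regular solution of (3) is given near $r=0$. Any continuation of $Y$ by (7) with $p>0$ continues $(U,V)$ as a solution of (3), because the equations for $m$ and $k$ propagate their definitions.

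For $\nu=0$ there is the constant solution $Y_*=(L,dL,L,L)$, where $(dL)^b=\alpha d$. The linearization at $Y_*$ is

$$
DZ=(A+\rho B)Z, \tag{8}
$$

where
$$
\begin{aligned}
A(m,p,w,k)&=\big(p-dm,\ (\alpha-2)p-\alpha dw,\ p-dw,\ (2-\alpha)(w-k)\big),\\
B(m,p,w,k)&=\big(0,\ p-dm,\ \tau(w-k),\ 0\big).
\end{aligned}
$$
The coordinate vectors $e_m$ and $e_k$ are eigenvectors of $A$, with eigenvalues $-d$ and $\gamma_0=\alpha-2$. The other eigenvalues are the roots $\gamma_\pm=-\theta\pm i\omega$ of $\gamma^2+2\theta\gamma+2d$. Their eigenvectors $e_+$ and $e_-=\overline{e_+}$ have equal $m$- and $w$-components.

No number $\gamma_0+2l$ or $\gamma_\pm+2l$ with integer $l\ge1$ is an eigenvalue. The recursion $(\gamma+2l-A)c_l=Bc_{l-1}$ therefore gives solutions of (8) of the form
$$Z_\pm=r^{\gamma_\pm}\big(e_\pm+O(\rho)\big),\qquad Z_0=r^{\gamma_0}\big(e_k+O(\rho)\big),$$
where the brackets are entire functions $\sum c_l\rho^l$. Let $H$ be the three-dimensional complex span of $Z_+,Z_-,Z_0$.

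### 2.2. Exterior solutions

**Lemma 5.** *There is a two-dimensional complex space $E$ of solutions of (8) with the following properties.*

*(a) Each $Z\in E$, continued analytically in $\rho$, satisfies $Z=Z_\infty+O(1/|\rho|)$ for $|\rho|\ge1$ and $|\arg\rho|\le\pi$, with a constant vector $Z_\infty$.*

*(b) For each $r_1>0$ there is an $\mathbb R^2$-valued $C^1$ map $\Pi$, defined near $(Y_*,0)$ and vanishing there, such that the complexification of $\Pi_0=\partial_Y\Pi(Y_*,0)$ has kernel $\{Z(r_1):Z\in E\}$. If $\Pi(Y(r_1),\nu)=0$, then the solution of (7) exists on $[r_1,\infty)$. On this interval $p$ and $w$ lie between positive constants, and $\rho(w-k)$ is bounded.*

*Proof.* Use the coordinates $S=(m,k)$ and $\Phi=(p-dm,\,w-k)$. Put $\Lambda=\operatorname{diag}(1,\tau)$ and $A_0=\operatorname{diag}(1,2-\alpha)$. Then (7) reads
$$2\rho S_\rho=A_0\Phi+\tfrac\nu\rho G_1(Y),\qquad 2\rho\Phi_\rho=\rho\Lambda\Phi+G_2(Y,\tfrac\nu\rho),$$
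where $G_1,G_2$ are smooth for $p>0$ and $G_2(Y_*,0)=0$. Likewise (8) reads

$$
2\rho S_\rho=A_0\Phi,\qquad2\rho\Phi_\rho=\rho\Lambda\Phi+A_1S+A_2\Phi \tag{9}
$$

with constant matrices $A_1,A_2$. On $[\rho_0,\infty)$ consider the integral equations

$$
\begin{aligned}
S(\rho)&=S_\infty-\int_0^\infty\Big[\frac{A_0\Phi+\nu G_1/\rho}{2\rho}\Big](\rho+s)\,ds,\\
\Phi(\rho)&=-\int_0^\infty e^{-s\Lambda/2}\Big[\frac{G_2}{2\rho}\Big](\rho+s)\,ds,
\end{aligned}\tag{10}
$$

for continuous functions with norm $\sup|S|+\rho_0^{-1/2}\sup|\rho\Phi|$.

The right side is a $C^1$ map near $Y_*$. At $Y=Y_*$, $\nu=0$, its derivative in $Y$ has norm $O(\rho_0^{-1/2})$. For large $\rho_0$, the implicit function theorem gives solutions depending in a $C^1$ way on $(S_\infty,\nu)$ near $((L,L),0)$.

Their derivatives in $S_\infty$ at the base point solve the linearized form of (10) and span a two-dimensional space $E$. Continue the nonlinear family to $r=r_1$ by the flow of (7). The inverse function theorem gives a defining map $\Pi$ for this family, which proves (b).

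For (a), solve the linearized form of (10) for holomorphic functions on
$$\mathcal D=\{\rho\in\mathbb C:\operatorname{dist}(\rho,(-\infty,0])\ge\rho_0\}.$$
For $\rho\in\mathcal D$ and $s\ge0$ we have $\rho+s\in\mathcal D$ and
$$|\rho|\le(1+s)|\rho+s|,\qquad\int_0^\infty|\rho+s|^{-2}ds\le\pi/\rho_0.$$
So the linear operator again has norm $O(\rho_0^{-1/2})$. Hence each $Z\in E$ extends to $\mathcal D$, with $\Phi=O(|\rho|^{-1})$ and $S_\rho=O(|\rho|^{-2})$.

Integrating along the positive axis and then along circular arcs gives $Z-Z_\infty=O(|\rho|^{-1})$ in $\mathcal D$. For $|\rho|\ge1$, this difference solves a linear ODE with bounded coefficients and source $O(|\rho|^{-1})$. Gronwall's inequality along vertical segments of length at most $\rho_0$ extends the bound to both sides of the negative axis. ∎

### 2.3. Transversality

**Lemma 6.** *For every $\tau>0$, we have $Z_0\notin E$ and $E\not\subset H$.*

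*Proof.* Suppose $Z_0\in E$. By Lemma 5(a), the entire function $(2\rho)^{1-\alpha/2}Z_0$ is $o(|\rho|)$ at infinity, so it is constant. But its coefficient of $\rho$ is $(\alpha-A)^{-1}Be_k\ne0$. Thus $Z_0\notin E$.

Now suppose $E\subset H$. For $Z\in E$, define its jump across the negative $\rho$-axis:
$$J(x)=Z|_{\rho=xe^{i\pi}}-Z|_{\rho=xe^{-i\pi}},\qquad x>0.$$

*Step 1: the jumps form a two-dimensional space.* If $Z=\sum_{j\in\{+,-,0\}}c_jZ_j$, then
$$J=\sum_jc_j(1-e^{-i\pi\gamma_j})\,Z_j|_{\rho=xe^{i\pi}}.$$
Since $\gamma_\pm\notin\mathbb R$, the equality $J=0$ forces $c_\pm=0$. Then $Z=0$, because $Z_0\notin E$.

From now on $m,w,k,S,\Phi$ denote components of $J$. The vectors $e_\pm$ and $e_k$ all satisfy $m=w$. By the formula above and (6),

$$
J=O(x^{-\theta/2}),\qquad w-m=O(x^{1-\theta/2})\qquad\text{as }x\to0. \tag{11}
$$

*Step 2: the jumps decay exponentially.* By Lemma 5(a), $J=O(1/x)$ at infinity. By (9),

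$$
2xS'=A_0\Phi,\qquad2x\Phi'=-x\Lambda\Phi+A_1S+A_2\Phi. \tag{12}
$$

Put $h(x)=\int_x^\infty|\Phi|^2$. The first equation and the Cauchy–Schwarz inequality give $|S(x)|^2\le Ch(x)/x$. The second gives, for some $c>0$ and all large $x$,
$$(|\Phi|^2)'\le-2c|\Phi|^2+Cx^{-2}|S|^2.$$
Integrating over $(x,\infty)$ yields $h'\le-2ch+Cx^{-2}h\le-ch$. So $h$ decays exponentially. The two preceding inequalities then give the same for $S$ and $\Phi$.

*Step 3: some nonzero jump has vanishing moments.* Write $I_l\varphi=\int_0^\infty x^{d/2+l}\varphi\,dx$. Subtracting the equations for $w$ and $m$ gives
$$2\big(x^{d/2}(w-m)\big)'=-\tau x^{d/2}(w-k).$$
By (11) and Step 2, every jump satisfies $I_0(w-k)=0$. In other words, the second component of $I_0\Phi$ always vanishes. By Step 1 we can choose $J\ne0$ for which the first component vanishes too.

Integrating (12) by parts gives
$$-(d+2l+2)I_lS=A_0I_l\Phi,\qquad\Lambda I_{l+1}\Phi=(d+2l+2+A_2)I_l\Phi+A_1I_lS.$$
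Since $I_0\Phi=0$, induction gives $I_lJ=0$ for all $l\ge0$. By Step 2, the Fourier transform of $x^{d/2}J\,\mathbf 1_{x>0}$ is analytic in a strip. All its derivatives vanish at $0$, so $J=0$. This is a contradiction. ∎

### 2.4. Core solutions

For $\ell>0$ write
$$U=\ell^{-\alpha}\tilde U(r/\ell),\qquad V=\ell^{2-\alpha}\tilde V(r/\ell),\qquad\kappa=\ell^{2-\alpha}\tilde\kappa,$$
with $\tilde U(0)=1$ and $\tilde V(0)=0$. Then (3) becomes

$$
\begin{aligned}
\tilde U'(s)&=\tilde U^b\tilde V'+\tfrac{\ell^2}2s\tilde U+\int_0^s\Big(\frac xs\Big)^{N-1}\Big(\nu\tilde U^{b+1}-\tfrac{d\ell^2}2\tilde U\Big)dx,\\
\tilde V'(s)&=\int_0^s\Big(\frac xs\Big)^{N-1}\Big(-\tilde U+\tfrac{\tau\ell^2}2\big(\tilde\kappa+(\alpha-2)\tilde V+x\tilde V'\big)\Big)dx.
\end{aligned}\tag{13}
$$

This is a Volterra system for $(\tilde U,\tilde V,\tilde V')$ with bounded kernels. It has a unique local solution, which depends continuously on $(\ell,\tilde\kappa,\nu)$. Elliptic regularity gives smoothness at the origin.

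Let $(U_0,V_0)$ be the solution for $\ell=\nu=0$. Its variables satisfy $m_0=w_0$ and
$$Dp_0=\alpha p_0-p_0^bw_0,\qquad Dw_0=p_0-dw_0.$$
Let $P$ be the projection onto $\mathbb Ce_k$ along $\operatorname{span}(e_m,e_+,e_-)$, and let $Q=I-P$. Both are real and commute with $A$. The vector $QY$ depends only on $(m,p,w)$.

**Lemma 7.** *The solution $(U_0,V_0)$ is global, with $U_0>0$. For some $c_*\in\mathbb C\setminus\{0\}$,*
$$r^\theta Q\big(Y_0(r)-Y_*\big)=\operatorname{Re}(c_*r^{i\omega}e_+)+O(r^{-\theta})\qquad\text{as }r\to\infty.$$

*Proof.* This is the classical Emden–Fowler argument. Put $q=p_0^{-b}Dp_0=\alpha p_0^{1-b}-w_0$. Then
$$Dq=-2\theta q-p_0+\alpha dp_0^{1-b}.$$
Choose $G$ with $G'(p)=p^{1-b}-\alpha dp^{1-2b}$. The energy $\frac12q^2+G(p_0)$ has $D$-derivative $-2\theta q^2$.

We have $G\to\infty$ as $p\to\infty$. If $b\ge1$, the same holds as $p\to0$. If $b<1$, normalize $G(0)=0$; the energy then tends to $0$ as $r\to0$ and is negative afterwards. In either case the forward orbit stays in a compact subset of $\{p>0\}$. By LaSalle's principle it converges to $(dL,L)$.

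This equilibrium is a focus. The complex eigencoordinate $\zeta$ of the orbit never vanishes, and $D\zeta=\gamma_+\zeta+O(|\zeta|^2)$. Hence $D\log(r^{-\gamma_+}\zeta)=O(|\zeta|)$ is integrable against $dr/r$ at infinity. This gives $\zeta=c_*r^{\gamma_+}(1+O(r^{-\theta}))$ with $c_*\ne0$. Both $Y_0$ and $e_+$ satisfy $m=w$, so the claim follows. ∎

### 2.5. Proof of Theorem 2

We join a core solution on $[0,R\ell]$ to an exterior solution on $[r_1,\infty)$.

*Step 1: a linear boundary value problem.* By (6), the matrix $(r/s)^{A+\theta}Q$ is bounded for $r\ge s$, and $(r/s)^{A+\theta}P$ is bounded for $r\le s$. Consider
$$DW=(A+\theta+\rho B)W+\mathcal G\quad\text{on }[r_0,r_1],$$
with $QW(r_0)$ and $PW(r_1)$ prescribed. Integrate the $Q$-part forward and the $P$-part backward. The term $\rho BW$ is a small perturbation when $r_1$ is small, because $\int_0^{r_1}\rho\,dr/r=r_1^2/4$.

Fix such an $r_1$. The problem is then uniquely solvable, and

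$$
\sup|W|\le C\Big(|QW(r_0)|+|PW(r_1)|+\int_{r_0}^{r_1}|\mathcal G|\frac{dr}r\Big) \tag{14}
$$

with $C$ independent of $r_0\in(0,r_1)$.

*Step 2: parameters.* Take $\Pi$ from Lemma 5. By Lemma 6, $\Pi_0Z_0(r_1)\ne0$ and $\Pi_0$ maps $\{Z(r_1):Z\in H\}$ onto $\mathbb C^2$. After a real linear change of the target of $\Pi$, we therefore have
$$\Pi_0Z_0(r_1)=(1,0),\qquad c_*\Pi_0Z_+(r_1)=(c_1,c_2),\quad c_2\ne0.$$
Put $K_1=|c_1|+1$ and consider the box
$$|\tilde\kappa|\le K_0,\qquad|\zeta|\le K_1,\qquad e^{-\pi/\omega}\ell_0\le\ell\le\ell_0,$$
where $\zeta$ is real and $\ell_0$ is one of the arbitrarily small numbers with $c_2\ell_0^{-i\omega}=|c_2|$.

We will choose, in this order, $R$ large, $K_0$ large, $\ell_0$ small and $\nu_0$ small. Below, $o(1)$ denotes a quantity made arbitrarily small by the last two choices, uniformly on the box and for $0\le\nu\le\nu_0$. Constants in $O(R^{-\theta})$ are independent of all four choices.

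By continuous dependence in (13), the core solution $Y^c$ exists on $(0,R\ell]$, with $U>0$ and $V'<0$. By Lemma 7,

$$
R^\theta Q\big(Y^c(R\ell)-Y_*\big)=\operatorname{Re}(c_*R^{i\omega}e_+)+O(R^{-\theta})+o(1). \tag{15}
$$

The component $m$ contains a term of order $\nu/\ell^2$, which is $o(1)$ by the order of our choices.

*Step 3: the intermediate region.* On $[R\ell,r_1]$ write $Y=Y_*+(\ell/r)^\theta W$. Then (7) takes the form in Step 1, with $\mathcal G=\mathcal G(r,W)$. For $W$ in a fixed bounded set and $R$ large,
$$|\mathcal G|+|\partial_W\mathcal G|\le C(\ell/r)^\theta+C(\ell_0)\nu.$$
The integral of the right side against $dr/r$ is $O(R^{-\theta})+o(1)$.

The function
$$W_{\rm lin}=r^\theta\big[\operatorname{Re}(c_*\ell^{-i\omega}Z_+)+\zeta Z_0\big]$$
solves the equation with $\mathcal G=0$ and is uniformly bounded on $(0,r_1]$. It satisfies $QW_{\rm lin}(R\ell)=\operatorname{Re}(c_*R^{i\omega}e_+)+o(1)$. Impose
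$$QW(R\ell)=R^\theta Q\big(Y^c(R\ell)-Y_*\big),\qquad PW(r_1)=PW_{\rm lin}(r_1).$$
By (14) and (15), the contraction principle applies in the ball $\sup|W-W_{\rm lin}|\le1$. It gives a solution, continuous in the parameters, with

$$
\sup|W-W_{\rm lin}|=O(R^{-\theta})+o(1). \tag{16}
$$

In particular $Y=Y_*+O(R^{-\theta})$, so $p,w>0$ on $[R\ell,r_1]$.

*Step 4: matching.* Define
$$\mathcal M_0=k^c(R\ell)-k(R\ell),\qquad(\mathcal M_1,\mathcal M_2)=\ell^{-\theta}\Pi(Y(r_1),\nu).$$
By the definition of $k^c$ and (16),
$$
\begin{aligned}
\mathcal M_0&=R^{\alpha-2}\big(\tilde\kappa+(\alpha-2)V_0(R)\big)-L+O(R^{-\theta})+o(1),\\
\mathcal M_1&=\zeta+\operatorname{Re}(c_1\ell^{-i\omega})+O(R^{-\theta})+o(1),\\
\mathcal M_2&=\operatorname{Re}(c_2\ell^{-i\omega})+O(R^{-\theta})+o(1).
\end{aligned}
$$
Make the four choices in the stated order. Then $\mathcal M_0,\mathcal M_1,\mathcal M_2$ take opposite signs on the two $\tilde\kappa$-faces, $\zeta$-faces and $\ell$-faces of the box, respectively. By the Poincaré–Miranda theorem they have a common zero for each $\nu\in[0,\nu_0]$.

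At this zero, $Y^c(R\ell)=Y(R\ell)$, and Lemma 5(b) continues the solution to infinity. The bounds (4) follow from that lemma and the identity $\Delta V=-r^{-\alpha}\big(p+\tau\rho(w-k)\big)$.

For $\nu=0$ we may let $\ell_0\to0$. This gives profiles with $U(0)=\ell^{-\alpha}\to\infty$. ∎

## 3. The linearized flow

Fix a profile from Theorem 2. We work on $t\in[-T,0)$ with $T\le1$, so blow-up will occur at $t=0$. For $\xi\in\mathbb R^N$ put
$$\bar u=|t|^{-\alpha/2}U\Big(\frac{\xi}{\sqrt{|t|}}\Big),\qquad\bar v=|t|^{1-\alpha/2}V\Big(\frac{\xi}{\sqrt{|t|}}\Big)+\frac\kappa2\int_{-T}^t|s|^{-\alpha/2}ds+c_T,$$
where the constant $c_T$ is chosen in Section 4. By (3),
$$\bar u_t=\Delta\bar u-\nabla\cdot(\bar u^b\nabla\bar v)-\nu\bar u^{b+1},\qquad\tau\bar v_t=\Delta\bar v+\bar u.$$
With $\Theta=(|\xi|^2+|t|)^{1/2}$, the bounds (4) give

$$
\bar u+|\bar v_t|\le C\Theta^{-\alpha},\quad|\nabla\bar v|\le C\Theta^{1-\alpha},\quad\bar u^{b-1}|\nabla\bar v|\le C\Theta^{-1},\quad\bar u^b\le C\Theta^{-2}. \tag{17}
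$$

Define
$$\mathcal A(\phi,\psi)=b\bar u^{b-1}\phi\nabla\bar v+\bar u^b\nabla\psi,\qquad\mathcal B\phi=\nu(b+1)\bar u^b\phi.$$
Given $0<\varepsilon<(\alpha-1)/2$, put $\beta=\alpha/2-\varepsilon>1/2$ and
$$\|\phi\|_{(\gamma)}=\sup_{-T\le t<0}|t|^\gamma\|\phi(t)\|_\infty,\qquad[\phi,\psi]=\|\phi\|_{(\beta)}+\|\psi\|_{(\beta-1/2)}+\|\nabla\psi\|_{(\beta-1/2)}.$$

We use the standard heat semigroup bounds, valid for bounded times and $0\le\gamma<1$:

$$
\|\nabla e^{t\Delta}\varphi\|_{C^\gamma}\le Ct^{-\frac{1+\gamma}2}\|\varphi\|_\infty,\qquad\|e^{t\Delta}\nabla\cdot F\|_{C^\gamma}\le Ct^{-\frac{1+\gamma}2}\|F\|_\infty. \tag{18}
$$

They hold on $\mathbb R^N$, and for the Neumann semigroup on $\Omega$ when $F$ is tangent to $\partial\Omega$. They follow from the Gaussian bounds for the kernel and its derivatives. We also use

$$
\int_{-T}^t(t-s)^{-1/2}|s|^{-\gamma}ds\le C|t|^{1/2-\gamma}\qquad(\gamma>1/2). \tag{19}
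$$

**Lemma 8.** *There are arbitrarily small $\varepsilon>0$ for which there exist a finite-dimensional space $\mathcal V\subset C_c^\infty(\mathbb R^N)^2$ and a constant $C$ with the following property.*

*Let $T\le1$, and let $F,G$ be continuous in time with values in $C_0(\mathbb R^N)$, with $M:=\|F\|_{(\beta+1/2)}+\|G\|_{(\beta+1)}<\infty$. Then there is $(\varphi_1,\varphi_2)\in\mathcal V$, linear in $(F,G)$ and of norm at most $CM$, such that the mild solution of*
$$\phi_t=\Delta\phi-\nabla\cdot\mathcal A(\phi,\psi)-\mathcal B\phi+\nabla\cdot F+G,\qquad\tau\psi_t=\Delta\psi+\phi,$$
$$\phi(\xi,-T)=T^{-\beta}\varphi_1(\xi/\sqrt T),\qquad\psi(\xi,-T)=T^{1-\beta}\varphi_2(\xi/\sqrt T)$$
*satisfies $[\phi,\psi]\le CM$.*

*Proof.* It suffices to bound $\phi$ and $\nabla\psi$, since the bound for $\psi$ then follows from its equation and (19). By scaling we may take $T=1$.

Let $\mathcal X$ be the closure of $\{(\phi,\nabla\psi):\phi,\psi\in C_c^\infty\}$ in the supremum norm. By (17) and (18), the system is well posed in $\mathcal X$ on $[-1,-1/4]$. Put
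$$X_l(\xi)=\big(2^{-\alpha l}\phi,\ 2^{(1-\alpha)l}\nabla\psi\big)(2^{-l}\xi,-4^{-l}).$$
By self-similarity there is a bounded operator $\mathcal S$ on $\mathcal X$, independent of $l$, such that
$$X_{l+1}=\mathcal SX_l+f_l,\qquad\|f_l\|\le CM4^{-\varepsilon l},$$
with $f_l$ linear in $(F,G)$.

Let $\mathcal S_0$ be the corresponding operator with $\mathcal A=\mathcal B=0$. This free evolution is uniformly bounded on $[-1,0]$, so $\|\mathcal S_0^l\|\le C2^{(1-\alpha)l}$.

The difference $\mathcal S-\mathcal S_0$ is compact. Indeed, for data in the unit ball, (17) bounds $\mathcal A(\phi,\psi)$ and $\mathcal B\phi$ by $C(1+|\xi|)^{-1}$ on $[-1,-1/4]$. Their Duhamel contributions to $(\phi,\nabla\psi)$ have the same decay and are uniformly Hölder continuous, so the Arzelà–Ascoli theorem applies.

Outside the disc of radius $2^{1-\alpha}$, the spectrum of $\mathcal S$ therefore consists of isolated eigenvalues of finite algebraic multiplicity. Choose $\varepsilon<(\alpha-1)/2$, as small as desired, so that none has modulus $4^{-\varepsilon}$. Let $\mathcal P$ be the real, finite-rank spectral projection for the eigenvalues of larger modulus.

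By density, there is a finite-dimensional $\mathcal V\subset(C_c^\infty)^2$ that $(\varphi_1,\varphi_2)\mapsto\mathcal P(\varphi_1,\nabla\varphi_2)$ maps isomorphically onto $\mathcal P\mathcal X$. Choose the initial data in $\mathcal V$ so that
$$\mathcal PX_0=-\sum_{j\ge0}\mathcal S^{-j-1}\mathcal Pf_j,$$
where inverses are taken on $\mathcal P\mathcal X$. Then
$$X_l=\mathcal S^l(I-\mathcal P)X_0+\sum_{j<l}\mathcal S^{l-j-1}(I-\mathcal P)f_j-\sum_{j\ge l}\mathcal S^{l-j-1}\mathcal Pf_j.$$
The spectral gap gives $\|X_l\|\le CM4^{-\varepsilon l}$. Well-posedness on $[-1,-1/4]$ controls the intermediate times, and the estimate follows. ∎

## 4. Proof of Theorem 3

Multiplying $u$ and $v$ by $\chi^{1/b}$ reduces to $\chi=1$. This preserves the assumptions on $f$ and $g$, and replaces $\mu$ by $\mu\chi^{-(a-1)/b}$. Thus $\mu=\nu$ when $a=b+1$.

Choose $\varepsilon$ in Lemma 8 so small that

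$$
2\varepsilon\le\min\Big\{\frac12,\ 1-\frac{b'}b\Big\},\qquad\text{and}\qquad2\varepsilon\le\frac{b+1-a}b\ \text{ if }a<b+1. \tag{20}
$$

### Step 1. Geometry

In case (B) we work with functions and vector fields invariant under $O(n-N+1)$ acting on $x''$. Near $\Gamma$ we identify them with functions and vector fields of $\xi$. Then
$$\Delta_x=\Delta_\xi+h\cdot\nabla,\qquad\operatorname{div}_xF=\operatorname{div}_\xi F+h\cdot F,\qquad h=\frac{n-N}{|x''|}e_N,$$
and $h$ is smooth near $\Gamma$. In case (A) the same formulas hold with $h=0$.

Fix $r_*>0$ so small that $\{|\xi|\le2r_*\}$ lies in $\Omega$ and, in case (B), avoids $\{x''=0\}$. Let $0\le\eta(\xi)\le1$ be smooth, equal to $1$ for $|\xi|\le r_*$, and supported in $|\xi|<2r_*$. Constants below may depend on $r_*,u_*,v_*$, but not on $T$.

Choose $c_T$ so that $\bar v(\xi,-T)=0$ for $|\xi|=2r_*$. By (17), $\bar v$ is uniformly bounded for $r_*\le|\xi|\le2r_*$, and $|\bar v|\le C|t|^{(1-\alpha)/2}$ for $|\xi|\le2r_*$.

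### Step 2. A fixed point problem

Let $\mathcal Y$ be the Banach space of continuous triples $(F,G,K)$ on $\overline\Omega\times[-T,0)$, with $F$ a vector field tangent to $\partial\Omega$, and with finite norm
$$\|F\|_{(\beta+1/2)}+\|G\|_{(\beta+1)}+\|K\|_{(\beta)}.$$
For a triple in its closed unit ball, solve the Neumann problem
$$\phi^o_t=\Delta\phi^o+\nabla\cdot F+G,\qquad\tau\psi^o_t=\Delta\psi^o+\phi^o+K,\qquad(\phi^o,\psi^o)(-T)=(u_*,v_*).$$
By (18) and (19), $[\phi^o,\psi^o]\le C$.

Next apply Lemma 8 with the forcing pair $\big(-\eta\mathcal A(\phi^o,\psi^o),\,-\eta\mathcal B\phi^o\big)$. By (17), this gives $(\phi^i,\psi^i)$ with $[\phi^i,\psi^i]\le C$. The functions $u^i=\bar u+\phi^i$ and $v^i=\bar v+\psi^i$ satisfy
$$u^i_t=\Delta_\xi u^i-\operatorname{div}_\xi J-I,\qquad\tau v^i_t=\Delta_\xi v^i+u^i,$$
where
$$J=\bar u^b\nabla\bar v+\mathcal A(\phi^i,\psi^i)+\eta\mathcal A(\phi^o,\psi^o),\qquad I=\nu\bar u^{b+1}+\mathcal B\phi^i+\eta\mathcal B\phi^o.$$
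On $\Omega$ define
$$u=\eta u^i+\phi^o,\qquad v=\eta v^i+\psi^o,\qquad z=1-(1-z_0)\exp\Big(-\int_{-T}^tg(u_+)\,ds\Big).$$
Then $0\le z\le1$. With $e=2\nabla\eta+\eta h$, define $\mathcal N(F,G,K)=(\tilde F,\tilde G,\tilde K)$ by
$$
\begin{aligned}
\tilde F&=\eta J-f(u_+)\nabla v+eu^i,\\
\tilde G&=\eta I-\mu u_+^a+\lambda u_++(\Delta\eta-\nabla\cdot e)u^i-(\nabla\eta+\eta h)\cdot J,\\
\tilde K&=\delta z-\sigma v+e\cdot\nabla v^i+v^i\Delta\eta,
\end{aligned}
$$
with derivatives taken in $x$. By the product rule, a fixed point of $\mathcal N$ gives a mild solution of

$$
u_t=\Delta u-\nabla\cdot(f(u_+)\nabla v)+\lambda u_+-\mu u_+^a,\qquad\tau v_t=\Delta v-\sigma v+u+\delta z. \tag{21}
$$

### Step 3. Estimates

Say that a term of $\tilde F$, $\tilde G$ or $\tilde K$ *gains $\varsigma$* if it is bounded by $C|t|^\varsigma$ times $|t|^{-(\alpha+1)/2}$, $|t|^{-\alpha/2-1}$ or $|t|^{-\alpha/2}$, respectively. Membership in $\mathcal Y$ corresponds to a gain of $\varepsilon$. We claim that $\tilde F,\tilde G,\tilde K$ gain $\varepsilon(1+b/2)$.

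On $\Omega$, or on $\operatorname{supp}\eta$ for the inner quantities,
$$|u|+|u^i|\le C|t|^{-\frac\alpha2},\qquad|v|+|\nabla v|+|v^i|+|\nabla v^i|\le C|t|^{\frac{1-\alpha}2},\qquad|J|\le C|t|^{-\frac{\alpha+1}2}.$$
These bounds give the following gains:

- The term $eu^i$, the last three terms of $\tilde G$, and all of $\tilde K$ gain $1/2$.
- The term $(f(u_+)-u_+^b)\nabla v$ gains $1-b'/b$.
- If $a<b+1$, then $I=0$ and $\mu u_+^a$ gains $(b+1-a)/b$.

By (20), each is at least $2\varepsilon$. It remains to estimate

$$
\eta J-u_+^b\nabla v\qquad\text{and}\qquad\eta I-\nu u_+^{b+1}. \tag{22}
$$

Where $|\xi|\ge r_*$, Step 1 and (17) give $|u|+|\eta J|+|\eta I|\le C|t|^{-\beta}$ and $|\nabla v|\le C|t|^{1/2-\beta}$. There both expressions gain $\min\{1/2,\varepsilon(1+b)\}$.

Where $|\xi|<r_*$, write
$$u=|t|^{-\alpha/2}(U+\hat\phi),\qquad\nabla v=|t|^{(1-\alpha)/2}(\nabla V+\hat\Psi),\qquad|\hat\phi|+|\hat\Psi|\le C|t|^\varepsilon.$$
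Up to sign and the scaling factor, the first expression in (22) is

$$
\big[(U+\hat\phi)_+^b-U^b-bU^{b-1}\hat\phi\big]\nabla V+\big[(U+\hat\phi)_+^b-U^b\big]\hat\Psi. \tag{23}
$$

By (4), $|\nabla V|\le CU^{1-b/2}$. If $U\ge2|\hat\phi|$, the first term of (23) is at most
$$CU^{b/2-1}\hat\phi^2\le C|\hat\phi|^{1+b/2}.$$
If $U<2|\hat\phi|$, it is at most
$$C\big(|\hat\phi|^b+U^{b-1}|\hat\phi|\big)U^{1-b/2}\le C|\hat\phi|^{1+b/2}.$$
The second term of (23) is $O(|t|^{\varepsilon(1+\min\{b,1\})})$. So is
$$(U+\hat\phi)_+^{b+1}-U^{b+1}-(b+1)U^b\hat\phi,$$
which controls the second expression in (22). Since $\min\{b,1\}\ge b/2$, the claim follows. That is,

$$
|t|^{\beta+\frac12}|\tilde F|+|t|^{\beta+1}|\tilde G|+|t|^\beta|\tilde K|\le C|t|^{b\varepsilon/2}. \tag{24}
$$

### Step 4. Existence and positivity

By (24), $\mathcal N$ maps the unit ball into itself when $T$ is small. The field $\tilde F$ is tangent to $\partial\Omega$, because it equals $-f(u_+)\nabla\psi^o$ there.

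Fix $t_1<0$. On $[-T,t_1]$, the functions $\phi^o,\psi^o,\nabla\psi^o$ and their inner counterparts depend continuously on $(F,G,K)$ in the supremum norm. They are uniformly Hölder continuous by parabolic smoothing. On $[t_1,0)$, the weighted norm of $\mathcal N(F,G,K)$ is at most $C|t_1|^{b\varepsilon/2}$. Hence $\mathcal N$ is continuous and compact, and Schauder's theorem gives a fixed point.

The initial data are $u_*+\hat u$ and $v_*+\hat v$. With $y=\xi/\sqrt T$,
$$\hat u=\eta\,T^{-\alpha/2}\big(U(y)+T^\varepsilon\varphi_1(y)\big),\qquad\hat v=\eta\,T^{1-\alpha/2}\big(V(y)-V(2r_*/\sqrt T)+T^\varepsilon\varphi_2(y)\big).$$
The functions $\varphi_1,\varphi_2$ are uniformly bounded and supported in a fixed ball. Since $U>0$ and $V$ is strictly decreasing, both $\hat u$ and $\hat v$ are nonnegative for small $T$.

For small $T$ we also have $\hat u\le2\eta\bar u(-T)$. So $\int\hat u\le C'r_*^{\,d}$ with $C'$ independent of $r_*$, and this is small when $r_*$ is small.

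On compact subintervals of $[-T,0)$, the function $u$ solves a heat equation with bounded flux and bounded source, so it is an energy solution. Testing (21) with the negative part of $u$ and using $f(0)=0$ gives $u\ge0$. The maximum principle then gives $v\ge0$.

Since $u$ and $z$ are Hölder continuous, parabolic regularity [19], applied first to $v$ and then to $u$, shows that $(u,v,z)$ is a classical solution of (2). It is unique by the usual $L^2$ estimate for differences; see [1, §2.2].

Finally, $|u-\eta\bar u|\le C|t|^{-1/b+\varepsilon}$, and $(1-\eta)\bar u$ is bounded. Shifting time by $T$ gives (5).

### Step 5. The blow-up set

By (5), every point of $\Gamma$ is a blow-up point. In this step, all bounds are meant on compact subsets of $\overline\Omega\setminus\Gamma$. Suppose that
$$u=O(|t|^{-\gamma}),\qquad|v|+|\nabla v|=O(|t|^{-\gamma'}),\qquad0\le\gamma\le\beta,\quad\gamma'\ge0.$$
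This holds initially with $\gamma=\beta$ and $\gamma'=(\alpha-1)/2$.

Multiply the equations by cutoffs that vanish near $\Gamma$ and equal $1$ near $\partial\Omega$, and apply (18). The equation for $v$ lets us replace $\gamma'$ by any number greater than $(\max\{\gamma,\gamma'\}-\frac12)_+$. By iteration, any $\gamma'>(\gamma-\frac12)_+$ is allowed.

In the equation for $u$, discard the negative term $-\mu u^a$. This lets us replace $\gamma$ by any nonnegative number greater than
$$\max\big\{\gamma,\ b\gamma+(\gamma-\tfrac12)_+\big\}-\tfrac12.$$
Since $b\beta=1-b\varepsilon$, this quantity is at most $\gamma-\min\{\frac12,\,1-\frac b2,\,b\varepsilon\}$. After finitely many steps we reach $\gamma=0$, so $u$ is bounded away from $\Gamma$. ∎

## 5. Proof of Corollary 4

**Blow-up.** We have $1<\alpha<(n+2)/2$. If $2\le n\le6$, the convex function
$$\alpha\mapsto(n+2-2\alpha)^2-8(n-\alpha)$$
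is negative at $\alpha=1$ and nonpositive at $\alpha=(n+2)/2$. So $(n,b)$ is admissible and case (A) applies.

For general $n$, let $N\ge2$ be the least integer with $N+2>2\alpha$. Then $N\le n$. If $N=2$, the pair $(N,b)$ is admissible by the preceding paragraph. If $N\ge3$, then $0<N+2-2\alpha\le1$ and $8(N-\alpha)>4(N-2)\ge4$, so it is admissible again. Theorem 3 applies.

**Global existence.** We follow the maximal regularity argument of [13]. Suppose the maximal existence time $T$ is finite. Starting from a positive time, we may assume the data are regular. The component $z$ is bounded.

Fix $p>n\max\{1,b\}$. Test the first equation with $u^{p-1}$ and integrate the chemotactic term by parts twice. Young's inequality gives
$$\frac1p\frac d{dt}\int_\Omega u^p+\mu\int_\Omega u^{p+a-1}\le C\chi\int_\Omega\big(1+u^{p+b}+|\Delta v|^{p+b}\big)+|\lambda|\int_\Omega u^p.$$
Maximal regularity for the Neumann heat equation gives
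$$\int_0^t\!\!\int_\Omega|\Delta v|^{p+b}\le C\int_0^t\!\!\int_\Omega u^{p+b}+C_T,$$
with $C$ independent of $T$ and of the solution.

The damping absorbs the terms in $u^{p+b}$ if $a>b+1$, or if $a=b+1$ and $\mu/\chi$ is large. So $u$ is bounded in $L^p$ on $[0,T)$. Since $p>n$, the gradient $\nabla v$ is bounded. Then $f(u)\nabla v$ is bounded in $L^{p/b}$ with $p/b>n$, and Duhamel's formula bounds $u$ in $L^\infty$. The solution therefore extends beyond $T$, a contradiction. ∎
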